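\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Pitman transforms and the KP hierarchy of the directed landscape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the space and time translations of the directed landscape are the first two members of an infinite family of commuting, deterministic, measure-preserving flows. Every flow is mixing, and the $k$th flow moves the Busemann functions with exponent $1/(k+1)$. Thus the $1:2:3$ scaling of the KPZ class continues as $1:2:3:4:\cdots$. The flows are the scaling limit of the lattice obtained by iterating the Pitman transform on Brownian motions with several drifts, which is a stationary solution of the tropical discrete KP equation. For every $k$, this lattice has directions along which the fluctuations at distance $N$ have order $N^{1/(k+1)}$. We prove that they converge, with all moments, to a law that depends only on $k$. The cases $k=1,2$ are the Gaussian and Baik--Rains laws.

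The proof rests on one estimate: a displacement in the lattice whose mean effect hardly depends on the slope has almost no fluctuations. We obtain it by combining a planar exchange argument, which limits oscillations in the slope, with an average over a two-dimensional array of independent queue lengths.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{The directed landscape and its symmetries}
The directed landscape $\cL(x,s;y,t)$, $s<t$, of Dauvergne, Ortmann and Vir\'ag \cite{DOV} is the scaling limit of last passage percolation and the expected limit of all models in the Kardar--Parisi--Zhang (KPZ) class. Its law is preserved by translations of the plane, and by the scalings and shears that replace $\cL(x,s;y,t)$ with
\[
|\lambda|^{-1}\cL\bigl(\lambda|\lambda|x,|\lambda|^3s;\lambda|\lambda|y,|\lambda|^3t\bigr)
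\quad\text{and}\quad
\cL(x+cs,s;y+ct,t)+2c(y-x)+c^2(t-s).
\]
For an affine map $\phi(z)=\lambda z+c$ with $\lambda\ne0$, let $R_\phi$ be this scaling followed by this shear.

The jointly stationary solutions of the associated growth process are the Busemann functions \cite{RV,BSS}
\[
\fB_\theta(x,t):=\lim_{u\to\infty}\bigl[\cL(\theta u,-u;x,t)-\cL(\theta u,-u;0,0)\bigr],\qquad \theta\in\R.
\]
The mean of $\fB_\theta(x,t)$ is $2x\theta+t\theta^2$, so we may label the translation by $(x,t)$ with the polynomial $P(z)=2xz+tz^2$. With this labeling, $R_\phi$ conjugates the translation $P$ to the translation
\begin{equation}\label{eq:phiP}
\phi P:=|\lambda|^{-1}P\circ\phi^{-1}\qquad\text{(modulo constants)}.
\end{equation}
This rule makes sense in every degree. Our first theorem says that every polynomial acts on the landscape. Let $\cP$ be the space of real polynomials modulo constants, and let $\cP_k$ consist of those of degree at most $k$.

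\begin{theorem}[The hierarchy]\label{thm:main}
There are measurable maps $\Phi^P$, $P\in\cP$, which preserve the law of $\cL$, and mean zero functions $X_\theta(P)$ of $\cL$, $\theta\in\R$, with the following properties. Each identity holds almost surely for fixed values of the parameters.
\begin{enumerate}[label=\textup{(\roman*)}]
\item\label{m:group} \textup{(Group law)} $\Phi^{P+P'}=\Phi^P\circ\Phi^{P'}$ and $X_\theta(P+P')=X_\theta(P)+X_\theta(P')\circ\Phi^P$.
\item\label{m:low} \textup{(The first two flows)} If $P=2xz+tz^2$, then $\Phi^P$ is the translation by $(x,t)$, and $X_\theta(P)=\fB_\theta(x,t)-2x\theta-t\theta^2$.
\item\label{m:cov} \textup{(Scaling and shear)} $\Phi^{\phi P}\circ R_\phi=R_\phi\circ\Phi^P$ and $X_{\phi(\theta)}(\phi P)\circ R_\phi=|\lambda|^{-1}X_\theta(P)$.
\item\label{m:mom} \textup{(Exponents)} For $k\ge1$ and $1\le p<\infty$ there are $c,C>0$ such that, for all $P\in\cP_k$ and $\theta\in\R$,
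\[
c\sum_{j=1}^k|P^{(j)}(\theta)|^{\frac1{j+1}}\le\|X_\theta(P)\|_p\le C\sum_{j=1}^k|P^{(j)}(\theta)|^{\frac1{j+1}}.
\]
\item\label{m:mix} \textup{(Mixing)} For every nonconstant $P$, the flow $(\Phi^{sP})_{s\in\R}$ is continuous in probability and mixing.
\end{enumerate}
\end{theorem}

Theorem \ref{thm:main} is proved in Section \ref{sec:DL}. The flows use no additional randomness: $\Phi^P\cL$ is a function of $\cL$, and conversely. We write
\[
\chi_k:=X_0(z^k).
\]
By \ref{m:group} and \ref{m:cov}, $X_\theta(s(z-\theta)^k)$ has the law of $\sgn(s)|s|^{1/(k+1)}\chi_k$. The variable $\chi_1$ is standard Gaussian, and $\chi_2=\fB_0(0,1)$ has the Baik--Rains law \cite{BR} of stationary KPZ growth. We next describe a model in which all the $\chi_k$ appear as limits.

\subsection{The Pitman lattice}
A \emph{line of slope $\alpha$} is a continuous function $f:\R\to\R$ with $f(x)/x\to2\alpha$ as $|x|\to\infty$. A \emph{Brownian line} of slope $\alpha$ is a two-sided Brownian motion with variance $2$ and drift $2\alpha$. For lines $f,g$ of slopes $\alpha\ne\beta$, the \emph{Pitman transform} is
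\begin{equation}\label{eq:pitman}
\sigma(f,g):=(g+q,f-q),\qquad q(x):=\sup_{y:\,(\beta-\alpha)(x-y)\ge0}\bigl[(g-f)(y)-(g-f)(x)\bigr].
\end{equation}
It exchanges the two slopes, and $q$ is the length of a queue.

Let $\Lambda:=\bigoplus_{\alpha\in\R}\Z e_\alpha$. We call $\alpha$ a \emph{slope of} $n\in\Lambda$ if $n_\alpha\neq0$. A \emph{Pitman lattice} assigns to each edge $(n,n+e_\alpha)$ a line $b_\alpha(n)=b_\alpha(n;\cdot)$ of slope $\alpha$, vanishing at $0$, in such a way that
\begin{equation}\label{eq:square}
\bigl(b_\beta(n),b_\alpha(n+e_\beta)\bigr)=\sigma\bigl(b_\alpha(n),b_\beta(n+e_\alpha)\bigr)\quad\text{up to additive constants}
\end{equation}
for all $n$ and $\alpha\ne\beta$. Let $Q_{\alpha\beta}=Q_{\beta\alpha}$ be the value of $q(0)$ for the square at $n=0$. For $g=(n,x)\in G_1:=\Lambda\oplus\R$, let $T^g$ be the shift that replaces $b_\alpha(m;y)$ with $b_\alpha(m+n;x+y)-b_\alpha(m+n;x)$.

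\begin{proposition}\label{prop:lattice}
There is a random Pitman lattice, unique in law, in which the edges of every increasing lattice path carry independent Brownian lines. The shifts $T^g$ preserve its law. For each $\theta$ there are unique random variables $W_\theta(g)$, indexed by $g=(n,x)$ with $n_\theta=0$, such that
\[
W_\theta(e_\alpha)=-Q_{\alpha\theta},\qquad W_\theta(0,x)=b_\theta(0;x),\qquad W_\theta(g+h)=W_\theta(g)+W_\theta(h)\circ T^g.
\]
Their means are
\begin{equation}\label{eq:mean}
f_g(\theta):=\E W_\theta(g)=2x\theta-\sum_\alpha\frac{n_\alpha}{|\alpha-\theta|}.
\end{equation}
\end{proposition}

This proposition collects known properties of the Pitman transform \cite{OY,BBO,DV}. We include a proof in Section \ref{sec:alg}. In the plane spanned by $x$ and one vector $e_\alpha$, the function $W_\theta$ is the stationary solution of Brownian last passage percolation with slope $\theta$. The lattice couples these models for all $\alpha$.

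We will see that the lines are the increments of a function $M(n;x)$, which satisfies, for $\alpha<\beta<\gamma$,
\begin{equation}\label{eq:oct}
M(n+e_\beta)+M(n+e_\alpha+e_\gamma)=\max\bigl\{M(n+e_\alpha)+M(n+e_\beta+e_\gamma),\ M(n+e_\gamma)+M(n+e_\alpha+e_\beta)\bigr\}.
\end{equation}
This is the octahedron recurrence, the tropical form of Hirota's discrete Kadomtsev--Petviashvili (KP) equation \cite{Hir}. Miwa \cite{Miw} recovered the KP hierarchy by expanding the discrete shifts in powers of $1/\alpha$. The flows $\Phi^P$ arise from the same expansion, which explains our title. We do not claim that $\cL$ satisfies a differential equation.

\subsection{Multicritical fluctuations}
Fix distinct slopes $\alpha_1,\dots,\alpha_d,\theta$, identify $\Z^d$ with the span of the $e_{\alpha_i}$, and define $f_\nu$ by \eqref{eq:mean} for $\nu\in\R^d$. The map $\nu\mapsto(f_\nu'(\theta),\dots,f_\nu^{(d)}(\theta))$ is a linear isomorphism, by the Vandermonde determinant. The \emph{order} of $\nu\ne0$ is the least $k\ge1$ with $f^{(k)}_\nu(\theta)\ne0$. Every order from $1$ to $d$ occurs.

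\begin{theorem}[Multicritical limit theorem]\label{thm:multi}
Let $\nu$ have order $k$, and put $\kappa=f_\nu^{(k)}(\theta)/k!$. As $N\to\infty$,
\[
\frac{W_\theta(\lfloor N\nu\rfloor)-Nf_\nu(\theta)}{|\kappa N|^{1/(k+1)}}\Longrightarrow\sgn(\kappa)\,\chi_k,
\]
and all moments converge. In particular, $\operatorname{Var}W_\theta(\lfloor N\nu\rfloor)\sim\operatorname{Var}(\chi_k)\,|\kappa N|^{2/(k+1)}$, where $0<\operatorname{Var}(\chi_k)<\infty$.
\end{theorem}

Theorem \ref{thm:multi} is proved in Section \ref{sec:limits}. For example, take the slopes $1,2,3$, with $\theta=0$ and $\nu=(1,-16,27)$. Then $f_\nu(z)=-2-z^3/3+O(z^4)$. The variable $W_0(N\nu)$ is a signed sum of three total queue lengths, each fluctuating on the scale $N^{1/2}$, but the sum fluctuates on the scale $N^{1/4}$.

We do not identify the laws of the $\chi_k$ for $k\ge3$. All our results concern zero temperature and the full line.

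\subsection{Overview of our approach and its relation to previous work}

\subsubsection{Pitman transforms}
Our starting point is the work of Corwin, Gu and Sorensen \cite{CGS} on the periodic KPZ equation. They build its jointly invariant measures from Pitman transforms, and show that the slopes can be exchanged in any order, both on the circle and on the line. Braid relations for their transform are proved in \cite{Eng}. They also ask for the scaling limit of their dual chain, in which the transform is applied repeatedly. We treat the exchanges of slopes as a dynamical system and determine its large-scale limit. Links between Pitman transforms and discrete integrable systems in $1+1$ dimensions are surveyed in \cite{CS}.

The closest earlier result is due to Dauvergne and Vir\'ag \cite{DV}. They identify the part $n\ge0$ of the lattice with the multi-path Busemann functions of $\cL$, and they recover $\cL$ from it. In our language, this gives the second flow. We use their theorem only in Section \ref{sec:DL}, to identify our probability space with that of $\cL$. Sections \ref{sec:alg}--\ref{sec:moments}, where the flows are constructed, use no determinantal formula and no property of the landscape.

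\subsubsection{Other related work}
Quastel and Remenik \cite{QR} showed that distribution functions of the KPZ fixed point solve the KP equation. Their result concerns probabilities, while our flows act on samples. A discrete symmetry of the landscape, its duality, was found by Bhatia \cite{Bha1}; see \cite{Bha2} for a different dynamics on $\cL$. The exponents $1/(2m+1)$ occur in multicritical free fermion ensembles \cite{LMS,BBW}, and we do not know whether the limit laws there are related to ours. For $k=2$, the exponent in Theorem \ref{thm:multi} is classical, and its probabilistic proofs \cite{BCS} use the exit point of a geodesic. For $k\ge3$, the variable $W_\theta$ is a difference of last passage values of order $N$ disjoint paths, and we argue differently. To our knowledge, the flows and the limit theorems are new for all $k\ge3$.

\subsubsection{Our approach}
Write $X_\theta(g):=W_\theta(g)-f_g(\theta)$. If $g$ has size $N$ and boundedly many slopes, all at distance at least $|I|/2$ from an interval $I$, we prove that
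\begin{equation}\label{eq:informal}
\frac1{|I|}\int_I\E|X_\theta(g)|\,d\theta\le CN^\ve\Bigl(\frac1{|I|}+\osc_If_g\Bigr).
\end{equation}
There are two inputs. First, $\theta\mapsto W_\theta(g)$ can only make a bounded number of large oscillations. This comes from superposing two families of disjoint paths and switching along an alternating path, a standard device in total positivity (see \cite{DKK}). Hence $X_\theta$ and $X_{\theta'}$ are usually close for nearby $\theta,\theta'$. Second, if $X_\theta$ and $X_{\theta'}$ are close, then both are small. Indeed, the increment of $X_\theta$ in the direction $e_{\theta'}$ equals the increment of $X_{\theta'}$ in the direction $e_\theta$, and it is a difference of two i.i.d.\ arrays. A function on $\Z^2$ with such a gradient varies only logarithmically.

In a direction of order $k$ we have $\osc_If_g\approx N|I|^k$, and the two terms in \eqref{eq:informal} balance at $N^{1/(k+1)}$. More importantly, we can apply \eqref{eq:informal} to the \emph{difference} of two displacements whose means approximate the same polynomial. The result is a Cauchy sequence, and its limit is the flow.

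\subsubsection*{Outline}
Section \ref{sec:limits} states a strong approximation of the lattice by the flows and derives the limit theorems. Section \ref{sec:alg} constructs the lattice, and Section \ref{sec:key} proves \eqref{eq:informal}. The flows are built in Section \ref{sec:flows}, and their moments are bounded in Section \ref{sec:moments}. Section \ref{sec:DL} transfers the results to the landscape.

\subsection{Notation and conventions}
\begin{enumerate}
\item $\|Y\|_p$ is the $L^p$ norm, and $\|Y\|_*:=\inf\{a:\E e^{|Y|/a}\le2\}$. For independent centered $\xi_i$ we use the standard bound $\|\sum c_i\xi_i\|_*\le C(\sum c_i^2)^{1/2}\max\|\xi_i\|_*$.
\item $\osc_If:=\sup_If-\inf_If$, and $\pi^k_\theta f\in\cP_k$ is the Taylor polynomial of $f$ of degree $k$ at $\theta$.
\item The \emph{size} of $(n,x)\in G_1$ is $\sum_\alpha|n_\alpha|+|x|$, and its slopes are those of $n$.
\item Constants $c,C>0$ may change from line to line and may depend on $d,k,p,\ve$.
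\end{enumerate}

\section{Limits and properties of the flows}\label{sec:limits}

\subsection{Strong approximation}
The following theorem is proved in Section \ref{sec:DL}.

\begin{theorem}\label{thm:strong}
The Pitman lattice and the directed landscape can be coupled so that they generate the same $\sigma$-algebra up to null sets, and so that the following holds. For $k\ge1$, $\ve>0$, $\theta\in\R$ and $n\in\Lambda$ with $n_\theta=0$,
\[
\bigl\|X_\theta(n)-X_\theta(\pi_\theta^kf_n)\bigr\|_1\le C\sum_\alpha\frac{|n_\alpha|^{\frac1{k+2}+\ve}}{|\alpha-\theta|}.
\]
For every $p<\infty$, the same bound holds in $L^p$ with the exponent $\frac1{k+1}-c$, for some $c=c(k,p)>0$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
For $n=\lfloor N\nu\rfloor$, the polynomial $\pi^k_\theta f_n-\kappa N(z-\theta)^k$ has bounded coefficients, and $f_n(\theta)-Nf_\nu(\theta)$ is bounded. By Theorems \ref{thm:main} and \ref{thm:strong},
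\[
\bigl\|W_\theta(n)-Nf_\nu(\theta)-X_\theta\bigl(\kappa N(z-\theta)^k\bigr)\bigr\|_p=o\bigl(N^{1/(k+1)}\bigr)
\]
for every $p$. The last variable has the law of $\sgn(\kappa)|\kappa N|^{1/(k+1)}\chi_k$. The variance of $\chi_k$ is positive and finite by Theorem \ref{thm:main}\ref{m:mom}.
\end{proof}

\subsection{The full scaling limit}
The lattice with $d$ slopes converges to the first $d$ flows jointly. The limit does not depend on the slopes.

\begin{corollary}
Fix distinct $\alpha_1,\dots,\alpha_d,\theta_0$. For $P\in\cP_d$ and $\delta>0$, let $n_\delta(P)=\lfloor\nu\rfloor\in\Z^d$, where $\nu$ solves $\pi^d_{\theta_0}f_\nu=\delta^{-1}P((z-\theta_0)/\delta)$. As $\delta\to0$,
\[
\Bigl(\delta X_{\theta_0+\delta\theta}\bigl(n_\delta(P)\bigr)\Bigr)_{\theta\in\R,\,P\in\cP_d}\Longrightarrow\bigl(X_\theta(P)\bigr)_{\theta\in\R,\,P\in\cP_d}
\]
in finite-dimensional distributions, and all joint moments converge.
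\end{corollary}

\begin{proof}
Put $n=n_\delta(P)$, $\theta'=\theta_0+\delta\theta$ and $P_\delta=\delta^{-1}P((z-\theta_0)/\delta)$. Then $|n|\le C\delta^{-d-1}$. By Taylor's theorem, the $j$th derivative of $f_n-P_\delta$ at $\theta'$ is $O(\delta^{-j})$ for $1\le j\le d$. Theorems \ref{thm:strong} and \ref{thm:main}\ref{m:mom} give $\|X_{\theta'}(n)-X_{\theta'}(P_\delta)\|_p=o(1/\delta)$. By Theorem \ref{thm:main}\ref{m:cov}, the variables $\delta X_{\theta'}(P_\delta)$ have exactly the limiting joint law.
\end{proof}

\subsection{Two properties}
By Theorem \ref{thm:main}\ref{m:mom} and Kolmogorov's criterion, $P\mapsto X_\theta(P)$ has a continuous version on each $\cP_k$. The process $s\mapsto X_0(sz^k)$ has stationary increments, is self-similar of index $1/(k+1)$, and is H\"older continuous of every smaller order.

Next, if $P'=2xz+tz^2$, the group law gives
\[
\fB_\theta(x,t)\circ\Phi^P-\fB_\theta(x,t)=X_\theta(P)\circ\Phi^{P'}-X_\theta(P).
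\]
The right side is bounded in every $L^p$, uniformly in $(x,t)$. So each $\Phi^P$ preserves the Busemann functions at all distances up to a bounded error, even though the flow eventually renews the landscape in any fixed window.

\section{Algebraic structure of the lattice and proof of Proposition \ref{prop:lattice}}\label{sec:alg}

\subsection{A last passage formula}
Let $f_1,\dots,f_L$ be continuous functions, let $y<x$, and let $S=\{s_1<\dots<s_k\}\subseteq\{1,\dots,L\}$. Define
\begin{equation}\label{eq:M}
M_y(S;x):=\max\sum_{p=1}^k\Bigl[f_{s_p}(t_{p,s_p})+\sum_{i<s_p}\bigl(f_i(t_{p,i})-f_i(t_{p,i+1})\bigr)\Bigr],
\end{equation}
where the maximum is over $y\le t_{p,s_p}\le\dots\le t_{p,1}=x$ with $t_{p,i}\le t_{p+1,i+1}$. This is the last passage value of $k$ disjoint paths which start on the lines in $S$, and $t_{p,i}$ is the time at which path $p$ leaves line $i$. We write $Si$ for $S\cup\{i\}$.

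\begin{lemma}\label{lem:jacobi}
For $i<j$ outside $S$,
\begin{equation}\label{eq:jacobi}
M_y(Sj;x)-M_y(Si;x)=\max_{y\le z\le x}\bigl[M_y(S;z)+M_y(Sij;z)-2M_y(Si;z)\bigr].
\end{equation}
\end{lemma}

\begin{proof}
We use the matrix representation of \cite{BBO,OC}. By approximation we may take the $f_i$ smooth. For $\gamma>0$, solve
\[
Z_{j,i}'=\gamma f_i'Z_{j,i}+Z_{j,i+1},\qquad Z_{j,i}(y)=e^{\gamma f_j(y)}\mathbf 1\{i=j\},\qquad Z_{j,L+1}=0,
\]
and put $\tau_S=\det(Z_{j,i})_{j\in S,\,i\le|S|}$. By the Lindstr\"om--Gessel--Viennot formula, $\tau_S(x)$ is the integral of $e^{\gamma w}$, where $w$ is the sum in \eqref{eq:M}, over the $d_S=\sum_p(s_p-p)$ free variables. Hence
\[
\gamma^{-1}\log\bigl(\tau_S(z)/(z-y)^{d_S}\bigr)\to M_y(S;z)\qquad\text{as }\gamma\to\infty,
\]
uniformly for $z\in(y,x]$. Column operations show that $\tau_S$ is the Wronskian of $(Z_{j,1})_{j\in S}$. Jacobi's identity for Wronskians gives $(\tau_{Sj}/\tau_{Si})'=\tau_S\tau_{Sij}/\tau_{Si}^2$. The ratio $\tau_{Sj}/\tau_{Si}$ vanishes at $y$, since $d_{Sj}>d_{Si}$. Integrate from $y$ to $x$, note that $d_S+d_{Sij}-2d_{Si}=j-i-1\ge0$, and let $\gamma\to\infty$.
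\end{proof}

Consider a finite box $\prod_\alpha\{0,\dots,L_\alpha\}\subset\Lambda$. Let $f_1,\dots,f_L$ be lines listed in nondecreasing order of slope, $L_\alpha$ of which have slope $\alpha$. For $n$ in the box, let $S(n)$ consist of the first $n_\alpha$ lines of each slope $\alpha$. The \emph{sorted path} crosses the box by taking its steps in nondecreasing order of slope.

\begin{lemma}\label{lem:box}
The limits $M(n;x):=\lim_{y\to-\infty}M_y(S(n);x)$ exist. The increments $M(n+e_\alpha)-M(n)$ are lines of slope $\alpha$, equal $f_1,\dots,f_L$ along the sorted path, and satisfy \eqref{eq:square} on every square, with
\begin{equation}\label{eq:QM}
q=M(n+e_\alpha)+M(n+e_\beta)-M(n)-M(n+e_\alpha+e_\beta).
\end{equation}
\end{lemma}

\begin{proof}
Put $\mu_n=2\sum\alpha n_\alpha$. Call $n$ good if $M_y(S(n);\cdot)$ converges locally uniformly and, for each $\ve>0$, $|M_y(S(n);z)-\mu_nz|\le\ve|z|+C_\ve$ for all $y\le z$. Points of the sorted path are good, since $M_y(\{1,\dots,k\};\cdot)=f_1+\dots+f_k$.

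Let $\alpha<\beta$, and suppose that $n$, $n+e_\alpha$ and $n+e_\alpha+e_\beta$ are good. Apply \eqref{eq:jacobi} with $S=S(n)$, where $i$ and $j$ are the first unused lines of slopes $\alpha$ and $\beta$. The function being maximized is $2(\beta-\alpha)z+o(|z|)$, uniformly in $y$. Hence $n+e_\beta$ is good, and \eqref{eq:jacobi} holds with $y=-\infty$. This identity is \eqref{eq:square} together with \eqref{eq:QM}. Every increasing path across the box is reached from the sorted path by such moves, so all points are good.
\end{proof}

The three-term Pl\"ucker relation for the minors $\tau_S$ gives \eqref{eq:oct} in the same limit. We will not need it.

\subsection{The Burke property}
Pitman's inversion formula says that $\sigma$ is an involution, and that $(f,g)$ and $\sigma(f,g)$ have the same $q$. The Brownian Burke theorem \cite{HW,OY} says that $\sigma$ maps independent Brownian lines of slopes $(\alpha,\beta)$ to independent Brownian lines of slopes $(\beta,\alpha)$, up to additive constants.

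\begin{proof}[Proof of Proposition \ref{prop:lattice}]
In a box, apply Lemma \ref{lem:box} to independent Brownian lines. By the Burke theorem, every increasing path carries independent Brownian lines. The lines on any one path across the box determine all the others through \eqref{eq:square}. So the laws on different boxes are consistent, shift invariant and unique, and Kolmogorov's theorem gives the lattice. In a box containing the relevant points, set
\[
W_\theta(n,x)=M(n+e_\theta;x)-M(n;x)-M(e_\theta;0)+M(0;0).
\]
By \eqref{eq:QM}, this is obtained by summing shifts of $\mp Q_{\alpha\theta}$ and increments of $b_\theta$ along any path from $(0,0)$ to $(n,x)$ without steps $\pm e_\theta$. This gives the stated identities. Finally, $Q_{\alpha\theta}$ is the supremum of a Brownian motion with variance $4$ and drift $-2|\alpha-\theta|$. It is therefore exponential with rate $|\alpha-\theta|$, which gives \eqref{eq:mean}.
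\end{proof}

\begin{lemma}\label{lem:iid}
For $\alpha\ne\beta$, the variables $Q_{\alpha\beta}\circ T^{ie_\alpha+je_\beta}$, $i,j\in\Z$, are independent.
\end{lemma}

\begin{proof}
Let $\alpha<\beta$. In one application of $\sigma$, both $q(0)$ and the increments of the outputs on $(-\infty,0]$ are functions of the inputs on $(-\infty,0]$. They are independent of each other, because the inversion formula expresses $q(0)$ through the increments of the outputs on $[0,\infty)$. Now sweep a rectangle one square at a time, starting from the sorted path. By induction, the queue lengths collected so far are independent of each other and of the current lines on $(-\infty,0]$.
\end{proof}

\subsection{Symmetries}
Identify $(n,x)$ with $n+2xz\in\Lambda\oplus\cP_1$. An affine map $\phi(z)=\lambda z+c$ acts on $\Lambda$ by $e_\alpha\mapsto e_{\phi(\alpha)}$ and on $\cP$ by \eqref{eq:phiP}, so that $f_{\phi g}=|\lambda|^{-1}f_g\circ\phi^{-1}$ modulo constants. Let $R_\phi$ map the lattice $b$ to
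\[
b'_{\phi(\alpha)}(\phi n;x)=|\lambda|^{-1}b_\alpha(n;\lambda|\lambda|x)+2cx.
\]
This preserves \eqref{eq:square} and Brownian lines, and hence the law of the lattice. We have
\begin{gather}
X_\theta(g+h)=X_\theta(g)+X_\theta(h)\circ T^g,\label{eq:cocycle}\\
T^{\phi g}\circ R_\phi=R_\phi\circ T^g,\qquad X_{\phi(\theta)}(\phi g)\circ R_\phi=|\lambda|^{-1}X_\theta(g).\label{eq:cov}
\end{gather}
Exchanging $g$ and $h$ in \eqref{eq:cocycle} gives
\begin{equation}\label{eq:comm}
X_\theta(g)\circ T^h-X_\theta(g)=X_\theta(h)\circ T^g-X_\theta(h).
\end{equation}

\section{The fluctuation estimate}\label{sec:key}

In this section $I=[-1,1]$. Our goal is the following form of \eqref{eq:informal}, which is proved in Section \ref{sec:keyproof}.

\begin{proposition}\label{prop:key}
Let $g\in G_1$ have size at most $N\ge3$ and at most $d$ slopes, none of them in $(-2,2)$. For every $\ve>0$,
\[
\int_I\E|X_\theta(g)|\,d\theta\le CN^\ve\bigl(1+\osc_If_g\bigr).
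\]
\end{proposition}

\subsection{Oscillations in the slope}
We begin with a deterministic exchange inequality.

\begin{lemma}\label{lem:exchange}
Let $S,S'\subseteq\{1,\dots,L\}$ and $y<x,x'$. Call the elements of $S\setminus S'$ positive and those of $S'\setminus S$ negative. Suppose that $S\triangle S'$ is the disjoint union of an interval $A$ of $d+3$ integers with alternating signs and at most $d$ intervals of constant sign. Then there is a pair $D=\{i,i+1\}\subset A$ with
\[
M_y(S;x)+M_y(S';x')\le M_y(S\triangle D;x)+M_y(S'\triangle D;x').
\]
\end{lemma}

\begin{proof}
We first discretize. For $\delta>0$, take vertices $(k,i)$ with $k\ge0$ and $1\le i\le L$. Give the edge $(k,i)\to(k+1,i)$ the weight $f_i(y+(k+1)\delta)-f_i(y+k\delta)$, and give $(k,i+1)\to(k,i)$ the weight $0$. Attach a source to each $(0,i)$ by an edge of weight $f_i(y)$, and attach a sink to each $(k,1)$. Consider families of vertex-disjoint paths from the sources in $S$ to the sinks in the columns $\lceil(x-y)/\delta\rceil+p$, $1\le p\le|S|$. Their maximal weight tends to $M_y(S;x)$ as $\delta\to0$. Indeed, a configuration in \eqref{eq:M} gives such a family on replacing $t_{p,i}$ with the column $\lceil(t_{p,i}-y)/\delta\rceil+p$, and a family gives a configuration on truncating its times at $x$. Both operations move the times by $O(L\delta)$. So it suffices to treat the discrete network.

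Split each grid vertex into an entrance and an exit, joined by one edge. The network is still planar, with its sources and sinks on the outer face. Let $\Gamma$ and $\Gamma'$ be optimal families for $(S,x)$ and $(S',x')$. Delete their common edges and reverse the remaining edges of $\Gamma'$. At each internal vertex, the in-degree and the out-degree are then both $0$ or both $1$. We obtain disjoint cycles and paths. Each path runs from a positive terminal (a source used only by $\Gamma$, or a sink used only by $\Gamma'$) to a negative terminal (a source used only by $\Gamma'$, or a sink used only by $\Gamma$). By planarity, this pairing of the terminals is noncrossing.

In the cyclic order on the boundary, the terminals outside $A$ form at most $d+2$ runs of constant sign, namely $d$ runs of sources and two of sinks. If every element of $A$ were paired outside $A$, the partners would form an alternating sequence of length $d+3$, which is impossible. So two elements of $A$ are paired, and an innermost such pair $D$ consists of neighbors. Exchange the edges of $\Gamma$ and $\Gamma'$ along the path joining them. This gives two families of disjoint paths, with sources $S\triangle D$ and $S'\triangle D$, the same sinks, and the same total weight.
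\end{proof}

A finite real sequence is an \emph{$\eta$-zigzag} if its successive differences alternate in sign and exceed $\eta$ in absolute value.

\begin{lemma}\label{lem:zigzag}
Let $\theta_1<\dots<\theta_{d+3}$ be separated by at least $\Delta$. Let $g\in G_1$ have at most $d$ slopes, none in $[\theta_1,\theta_{d+3}]$. The probability that $(W_{\theta_j}(g))_{j\le d+3}$ is an $\eta$-zigzag is at most $Ce^{-c\eta\Delta}$.
\end{lemma}

\begin{proof}
Write $g=(n,x)$. For $\Theta=\{\beta_1,\dots,\beta_r\}\subseteq\{\theta_j\}$, put $e_\Theta=\sum_ie_{\beta_i}$ and
\[
Q(\Theta)=\sum_{i<j}Q_{\beta_i\beta_j}\circ T^{e_{\beta_1}+\dots+e_{\beta_{i-1}}}\ge0.
\]
Telescoping \eqref{eq:QM} gives
\begin{equation}\label{eq:expand}
M(n+e_\Theta;x)=M(n;x)+\sum_{\theta\in\Theta}\bigl[M(n+e_\theta;x)-M(n;x)\bigr]-Q(\Theta)\circ T^g,
\end{equation}
and likewise at $(0,0)$. Divide the $\theta_j$ alternately into two sets $\Theta_+$ and $\Theta_-$. Work in the smallest box that contains $n+e_{\Theta_+}$ and $e_{\Theta_-}$. The sets of lines attached to these two points satisfy the hypothesis of Lemma \ref{lem:exchange}, with $A$ the lines of slopes $\theta_j$. Letting $y\to-\infty$, we find neighbors $\theta_\pm\in\Theta_\pm$ whose exchange does not decrease $M(n+e_{\Theta_+};x)+M(e_{\Theta_-};0)$. Expand both sums by \eqref{eq:expand}, and discard the two terms $Q(\cdot)$ that appear after the exchange. This gives
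\[
W_{\theta_+}(g)-W_{\theta_-}(g)\le Q(\Theta_+)\circ T^g+Q(\Theta_-).
\]
If the sequence is an $\eta$-zigzag with its peaks at $\Theta_+$, the right side exceeds $\eta$. The right side is a sum of at most $(d+3)^2$ exponential variables with rates at least $\Delta$, and there are two choices of $\Theta_+$.
\end{proof}

\begin{corollary}\label{cor:variation}
Let $g\in G_1$ have at most $d$ slopes, none in $I$. Let $\theta_0<\dots<\theta_K$ be points of $I$ with spacing $\Delta\le1$, let $\psi$ be nondecreasing and $1$-Lipschitz, and put $y_j=\psi(X_{\theta_j}(g))$. For $\eta\ge2\osc_If_g$,
\[
\E\sum_{j<K}\bigl(|y_{j+1}-y_j|-\eta\bigr)_+\le(d+1)\,\E\Bigl(2\max_j|y_j|-\eta\Bigr)_++C\Delta^{-d-5}e^{-c\eta\Delta}.
\]
\end{corollary}

\begin{proof}
Let $\eta^*$ be the least $t\ge\eta$ such that $(y_j)$ has no $t$-zigzag of length $d+3$ as a subsequence. For $t\ge\eta$, such a zigzag gives a $(t/2)$-zigzag of $(W_{\theta_j}(g))$. By Lemma \ref{lem:zigzag} and a union bound, $K\,\E(\eta^*-\eta)\le C\Delta^{-d-5}e^{-c\eta\Delta}$.

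It remains to bound the sum with $\eta^*$ in place of $\eta$. Its $j$th term is the measure of the set of $u$ for which $[u,u+\eta^*]$ lies strictly between $y_j$ and $y_{j+1}$. For a given $u$, this happens for at most $d+1$ indices $j$, by the definition of $\eta^*$. All such $u$ lie in an interval of length $(2\max|y_j|-\eta)_+$.
\end{proof}

\subsection{Averaging over a plane}
The next lemma bounds $X_\theta$ in terms of $X_\theta-X_{\theta'}$.

\begin{lemma}\label{lem:average}
Let $g$ and $N$ be as in Proposition \ref{prop:key}, and put $Y_\theta=X_\theta(g)$ and $J=\lceil\log_2N\rceil$. If $\theta,\theta'\in I$, $0<\Delta=|\theta-\theta'|\le1$ and $\eta>0$, then
\[
\E\bigl(|Y_\theta|-2J\eta\bigr)_+\le J\,\E\bigl(|Y_\theta-Y_{\theta'}|-\eta\bigr)_++CJ\Delta^{-1}e^{-c\eta\Delta}.
\]
\end{lemma}

\begin{proof}
Let $U$ and $V$ be the operators of composition with $T^{e_\theta}$ and $T^{e_{\theta'}}$. Put $U_K=K^{-1}\sum_{i=0}^{K-1}U^i$, and define $V_K$ in the same way. By \eqref{eq:comm} and the symmetry of $Q=Q_{\theta\theta'}$,
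\[
(V-1)Y_\theta=(U-1)Y_{\theta'}=\xi:=Q-Q\circ T^g.
\]
We have $V_K-V_{2K}=-\frac K2V_K^2(V-1)$, and similarly for $U$. Therefore
\begin{equation}\label{eq:dyadic}
\begin{aligned}
(U_KV_K-U_{2K}V_{2K})Y_\theta&=U_K(V_K-V_{2K})Y_\theta+(U_K-U_{2K})V_{2K}Y_\theta\\
&=-\tfrac K2\bigl(U_KV_K^2+U_K^2V_{2K}\bigr)\xi+(U_K-U_{2K})V_{2K}(Y_\theta-Y_{\theta'}).
\end{aligned}
\end{equation}
The operators $U_KV_K^2$ and $U_K^2V_{2K}$ are convex combinations of the $U^iV^j$, with coefficients at most $K^{-2}$. So their coefficients have $\ell^2$ norm at most $1/K$. Apply Lemma \ref{lem:iid} separately to $Q-\E Q$ and $Q\circ T^g-\E Q$. We find that the first term in the last line of \eqref{eq:dyadic} has $\|\cdot\|_*$ at most $C/\Delta$.

Next we claim that $\|U_KY_\theta\|_*\le C\sqrt{N/K}$. By \eqref{eq:cocycle}, $Y_\theta$ is a sum of shifts of the variables $X_\theta(n_\alpha e_\alpha)$ and $X_\theta(0,x)$. By Lemma \ref{lem:iid}, $KU_KX_\theta(n_\alpha e_\alpha)$ is, up to sign, a sum of $K|n_\alpha|$ independent centered exponentials of rate at least $1$. Also, $KU_KX_\theta(0,x)$ is a sum of $K$ independent centered Gaussians of variance $2|x|$. The claim follows.

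Sum \eqref{eq:dyadic} over $K=1,2,4,\dots,2^{J-1}$, and use the claim with $K=2^J$. We obtain
\[
Y_\theta=\Xi+\sum_{i,j}c_{ij}U^iV^j(Y_\theta-Y_{\theta'}),\qquad\|\Xi\|_*\le CJ/\Delta,\qquad\sum_{i,j}|c_{ij}|\le J.
\]
Hence $(|Y_\theta|-2J\eta)_+\le(|\Xi|-J\eta)_++\sum|c_{ij}|U^iV^j(|Y_\theta-Y_{\theta'}|-\eta)_+$. Now take expectations.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}\label{sec:keyproof}
Keep the notation $Y_\theta$ and $J$, and put
\[
\Psi(r)=\int_I\E(|Y_\theta|-r)_+\,d\theta,\qquad r_0=4J^3(1+\osc_If_g).
\]
Since $\|Y_\theta\|_*\le C\sqrt N$, we have $\Psi(r)\le C$ for $r\ge N$. We claim that
\begin{equation}\label{eq:recursion}
\Psi(r)\le4J\,\Psi(H)+CJ^4H/r\qquad\text{for }r_0\le r\le N\text{ and }H\ge r.
\end{equation}
Take $\eta=r/(2J)$ and $\Delta=J^2/\eta$. Then $\eta\ge2\osc_If_g$ and $1/N\le\Delta\le1$. Since $\eta\Delta=J^2$, the error terms in Corollary \ref{cor:variation} and Lemma \ref{lem:average} are bounded by a constant. Apply Lemma \ref{lem:average} with $\theta'=\theta+\Delta$ if $\theta\le0$, and with $\theta'=\theta-\Delta$ otherwise. This gives
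\[
\Psi(r)\le C+2J\int_{-1}^{1-\Delta}\E\bigl(|Y_{\theta+\Delta}-Y_\theta|-\eta\bigr)_+\,d\theta.
\]
Let $\psi$ be the projection of $\R$ onto $[-H,H]$. For real $u,v$,
\[
(|u-v|-\eta)_+\le(|\psi(u)-\psi(v)|-\eta)_++(|u|-H)_++(|v|-H)_+.
\]
The last two terms contribute at most $2\Psi(H)$ to the integral. For the first term, write the integral as a sum over a grid of spacing $\Delta$, integrated over the offset of the grid in $[0,\Delta)$. By Corollary \ref{cor:variation}, it contributes at most $CH\Delta=2CJ^3H/r$. This proves \eqref{eq:recursion}.

Iterate \eqref{eq:recursion} with $H=N^\ve r$, starting from $r_0$. After at most $\lceil1/\ve\rceil$ steps the argument exceeds $N$. Hence $\Psi(r_0)\le CJ^{C}N^\ve$. The integral in the proposition is at most $2r_0+\Psi(r_0)$, and $\ve$ is arbitrary.\qed

\section{Construction of the flows}\label{sec:flows}

Let $G_k=\Lambda\oplus\cP_k$. For $g=n+P\in G_k$, put $f_g=f_n+P$, a function defined modulo constants. For $n_\theta=0$, put
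\[
\rho^k_\theta(n):=n-\pi^k_\theta f_n\in G_k.
\]
This is the displacement $n$ with its first $k$ Taylor coefficients at $\theta$ removed. It is additive in $n$, it satisfies $\phi\rho^k_\theta(n)=\rho^k_{\phi(\theta)}(\phi n)$, and
\begin{equation}\label{eq:split}
g=\rho_\theta^k(n)+\pi_\theta^kf_g\qquad\text{for }g=n+P\in G_k.
\end{equation}
Until Section \ref{sec:DL}, a measure-preserving map means an automorphism of the measure algebra. We still write $Y\circ T$ for its action on random variables.

\begin{proposition}\label{prop:flows}
The action $T$ and the variables $X_\theta$ extend successively to each $G_k$. The extension of $T$ is a measure-preserving action, the variables $X_\theta(n+P)$ with $n_\theta=0$ are integrable with mean zero, and \eqref{eq:cocycle} and \eqref{eq:cov} hold. With the notation $|g|_\theta:=\E|X_\theta(g)|$, we have, for every $\ve>0$,
\begin{equation}\label{eq:rate}
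|\rho_\theta^k(me_\alpha)|_\theta\le\frac{C|m|^{\frac1{k+2}+\ve}}{|\alpha-\theta|},\qquad m\in\Z,\quad\alpha\ne\theta.
\end{equation}
\end{proposition}

The proof is by induction on $k$ and occupies this section. We first record some consequences of \eqref{eq:cocycle} and \eqref{eq:cov} on $G_k$. The function $|\cdot|_\theta$ is even and subadditive, and
\[
\E|X_\theta(g)-X_\theta(h)|=|g-h|_\theta,\qquad|\phi g|_{\phi(\theta)}=|g|_\theta/|\lambda|.
\]
In particular, $|\alpha-\theta|\,|\rho^k_\theta(me_\alpha)|_\theta$ depends only on $k$ and $|m|$. Expanding $P\in\cP_k$ in powers of $z-\theta$ gives
\begin{equation}\label{eq:poly}
|P|_\theta\le C\sum_{j=1}^k|P^{(j)}(\theta)|^{\frac1{j+1}}.
\end{equation}
The integrals below are well defined. Indeed, on $G_1$ the quantity $|g|_\theta$ is a Borel function of $\theta$, $x$ and the slopes, and Borel dependence on the parameters passes to the limits that we take.

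\subsection{The first flow}
For $k=1$, only \eqref{eq:rate} needs proof. By scaling, Proposition \ref{prop:key} gives the case $k=1$ of the following statement. Suppose that $g=n+P\in G_k$, that $n$ has at most $d$ slopes, none in $(-2\ell,2\ell)$, and that $\sum|n_\alpha|$ and all the numbers $\ell^{j+1}|P^{(j)}(0)|$ are at most $N\ge3$. Then
\begin{equation}\label{eq:keyk}
\frac1\ell\int_{-\ell}^{\ell}|g|_\theta\,d\theta\le CN^\ve\Bigl(\frac1\ell+\osc_{[-\ell,\ell]}f_g\Bigr).
\end{equation}
Apply this to $g=\rho_0^1(me_1)$ with $\ell=|m|^{-1/3}/2$. On $[-\ell,\ell]$ we have $|f_g'|\le C|m|\ell$, so the right side is at most $C|m|^{1/3+\ve}$. By \eqref{eq:split} and \eqref{eq:poly}, $|g-\rho^1_\theta(me_1)|_\theta\le C(|m|\ell)^{1/2}\le C|m|^{1/3}$. Since $|1-\theta|\,|\rho^1_\theta(me_1)|_\theta$ does not depend on $\theta$, this proves \eqref{eq:rate} for $k=1$.

\subsection{Approximation by lattice shifts}
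Put $c_k(\alpha)=-1/(|\alpha|\alpha^k)$. This is the coefficient of $z^k$ in the expansion of $f_{e_\alpha}$ at $0$.

\begin{lemma}\label{lem:approx}
Assume Proposition \ref{prop:flows} up to level $k$. Let $P\in\cP_k$ have coefficients bounded by $N\ge3$. There is $h\in G_1$ of size at most $N^C$, with at most $k-1$ slopes, all at least $N$, such that
\[
|P-h|_\theta\le C/N\quad\text{and}\quad|P'(\theta)-f_h'(\theta)|\le C/N\qquad\text{for }|\theta|\le1.
\]
Consequently \eqref{eq:keyk} holds on $G_k$. Lemma \ref{lem:zigzag} also holds for $g=n+P\in G_k$, with $W_\theta(g):=f_g(\theta)+X_\theta(g)$, provided that $n$ has at most $d-k+1$ slopes.
\end{lemma}

\begin{proof}
For $k=1$ take $h=P$. For $k\ge2$, let $s$ be the coefficient of $z^k$ in $P$. Put $\alpha=N^A$ for a large constant $A$, and let $m=\lfloor s/c_k(\alpha)\rfloor$ and $u=\rho_0^k(me_\alpha)$. Then
\[
P+u=me_\alpha+s'z^k+P_1,
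\]
where $|s'|\le\alpha^{-k-1}$, and $P_1\in\cP_{k-1}$ has coefficients at most $N^C$. We have $|m|\le2N\alpha^{k+1}$, and the first $k$ derivatives of $f_u$ are $O(N/\alpha)$ on $[-1,1]$. By \eqref{eq:split}, \eqref{eq:rate} and \eqref{eq:poly},
\[
|u|_\theta+|s'z^k|_\theta\le C\alpha^{-1}(N\alpha^{k+1})^{\frac1{k+2}+\ve}+C(N/\alpha)^{\frac1{k+1}}\le C/N
\]
if $\ve$ is small and $A$ is large. Take $h=me_\alpha+h_1$, where $h_1$ approximates $P_1$ by induction, with $N^C$ in place of $N$.

For \eqref{eq:keyk}, scale to $\ell=1$ and apply Proposition \ref{prop:key} to $n+h$. For Lemma \ref{lem:zigzag}, move the points $\theta_j$ into $[-1,1]$ by an affine map, apply the lemma to $n+h$, and let $N\to\infty$. Being an $\eta$-zigzag is an open condition, so the bound passes to the limit.
\end{proof}

\subsection{The inductive step}
Let $k\ge2$, and assume Proposition \ref{prop:flows} up to level $k-1$. Fix $s\in\R$. In this subsection constants may depend on $s$. Define
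\begin{equation}\label{eq:v}
m(\alpha)=\lfloor s/c_k(\alpha)\rfloor,\qquad v(\alpha)=v_s(\alpha)=\rho_0^{k-1}\bigl(m(\alpha)e_\alpha\bigr)\in G_{k-1}.
\end{equation}
Thus $v(\alpha)$ makes about $|s||\alpha|^{k+1}$ steps of slope $\alpha$ and then undoes their effect with the first $k-1$ flows. As $|\alpha|\to\infty$, the derivatives of $f_{v(\alpha)}$ converge locally uniformly to those of $sz^k$. The $k$th flow will be the limit of $T^{v(\alpha)}$.

\begin{lemma}\label{lem:cauchy}
If $a$ is large and $|\alpha_1|,|\alpha_2|\ge a$, then $|v(\alpha_1)-v(\alpha_2)|_0\le Ca^{\ve-\frac1{k+2}}$.
\end{lemma}

\begin{proof}
We may take $\ve$ small. By summing over dyadic scales, it suffices to treat $|\alpha_1|,|\alpha_2|\in[a,4a]$. Put $\ell=a^{1/(k+2)}$. Fix $|\alpha|\in[a,4a]$ and $\beta\in[5a,8a]$, and put
\[
n=m(\alpha)e_\alpha-m(\beta)e_\beta,\qquad g=\rho_0^{k-1}(n)=v(\alpha)-v(\beta).
\]
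At $0$, the first $k-1$ derivatives of $f_g$ vanish and the $k$th is $O(a^{-k-1})$. On $[-\ell,\ell]$, the derivative of order $k+1$ is $O(1/a)=O(\ell^{-k-2})$. Hence $|f_g^{(j)}|\le C\ell^{-j-1}$ on $[-\ell,\ell]$ for $1\le j\le k$. It follows that the oscillation of $f_g$ is at most $C/\ell$, and by \eqref{eq:poly} that $|\pi_\theta^{k-1}f_g|_\theta\le C/\ell$. Now \eqref{eq:keyk} and \eqref{eq:split} give
\begin{equation}\label{eq:c1}
\frac1\ell\int_{-\ell}^\ell|\rho_\theta^{k-1}(n)|_\theta\,d\theta\le\frac{Ca^\ve}\ell.
\end{equation}

We convert this average over $\theta$ into an average over $\beta$. The affine map $\phi(z)=\alpha(z-\theta)/(\alpha-\theta)$ sends $\theta$ to $0$, fixes $\alpha$, and has derivative close to $1$. Put $\beta'=\phi(\beta)$. Then $|\beta'-\beta|\le C\ell$, and
\[
\phi\rho_\theta^{k-1}(n)=v(\alpha)-v(\beta')+\rho_0^{k-1}\bigl((m(\beta')-m(\beta))e_{\beta'}\bigr).
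\]
We have $|m(\beta')-m(\beta)|\le Ca^k\ell$. By \eqref{eq:rate} at level $k-1$, the last term has $|\cdot|_0$ at most $Ca^\ve(\ell/a)^{1/(k+1)}=Ca^\ve/\ell$. So \eqref{eq:c1} holds with the integrand $|v(\alpha)-v(\beta')|_0$. Integrate it over $\beta\in[5a,8a]$. For each $\theta$, the image of this interval under $\phi$ contains $[6a,7a]$. Therefore
\[
\frac1a\int_{6a}^{7a}|v(\alpha)-v(\beta')|_0\,d\beta'\le\frac{Ca^\ve}\ell.
\]
This holds for both $\alpha=\alpha_1$ and $\alpha=\alpha_2$, and the triangle inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flows}]
\emph{Step 1: convergence for every $\theta$.} Fix $c,\theta\in\R$. By \eqref{eq:split}, \eqref{eq:rate} and \eqref{eq:poly} at level $k-1$,
\begin{equation}\label{eq:small}
|\rho_c^{k-1}(m'e_\alpha)|_\theta\to0\qquad\text{as }|\alpha|\to\infty,\text{ if }m'=O(|\alpha|^k).
\end{equation}
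Let $v^c(\alpha)$ be the image of $v(\alpha-c)$ under $z\mapsto z+c$. By \eqref{eq:split},
\[
v(\alpha)-v^c(\alpha)=\rho_c^{k-1}\bigl((m(\alpha)-m(\alpha-c))e_\alpha\bigr)+\pi_c^{k-1}f_{v(\alpha)}.
\]
The last polynomial tends to $sz^k-s(z-c)^k\in\cP_{k-1}$. Hence
\begin{equation}\label{eq:shear}
\bigl|v(\alpha)-v^c(\alpha)-\bigl(sz^k-s(z-c)^k\bigr)\bigr|_\theta\to0.
\end{equation}
By Lemma \ref{lem:cauchy} and \eqref{eq:cov}, $v^\theta(\alpha)$ is Cauchy for $|\cdot|_\theta$. By \eqref{eq:shear} with $c=\theta$, so is $v(\alpha)$. Define $X_\theta(sz^k)$ as the $L^1$ limit of $X_\theta(v(\alpha))$ as $|\alpha|\to\infty$.

\emph{Step 2: convergence of the maps.} By \eqref{eq:comm},
\begin{equation}\label{eq:generator}
b_\theta(0;x)\circ T^g=b_\theta(0;x)+X_\theta(g)\circ T^{(0,x)}-X_\theta(g).
\end{equation}
So $b_\theta(n;x)\circ T^{v(\alpha)}$ converges in $L^1$ for all $\theta,n,x$. These variables generate the $\sigma$-algebra, and the maps preserve the measure. Hence $Y\circ T^{v(\alpha)}$ converges in $L^1$ for every $Y\in L^1$. The same holds for $-v(\alpha)$, and the two limits are inverse to each other. This defines the measure-preserving map $T^{sz^k}$.

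\emph{Step 3: the identities.} For $g\in G_{k-1}$, define $T^{g+sz^k}$ and $X_\theta(g+sz^k)$ as the limits along $g+v_s(\alpha)$. By \eqref{eq:small}, $v_s+v_{s'}-v_{s+s'}$ tends to $0$ in every $|\cdot|_\theta$. So $T$ is an action of $G_k$, and \eqref{eq:cocycle} holds. For $\phi(z)=\lambda z$ we have $\phi v_s(\alpha)=v_{s'}(\lambda\alpha)$ with $s'z^k=\phi(sz^k)$, which gives \eqref{eq:cov}. For $\phi(z)=z+c$, \eqref{eq:cov} follows from \eqref{eq:shear}.

\emph{Step 4: the rate.} It suffices to prove \eqref{eq:rate} for large negative $m$, with $\theta=0$ and $\alpha=|m|^{1/(k+1)}$. Then $\rho_0^k(me_\alpha)=v_1(\alpha)-z^k$. By Lemma \ref{lem:cauchy},
\[
\alpha\,|\rho_0^k(me_\alpha)|_0\le C\alpha^{\frac{k+1}{k+2}+\ve}\le C|m|^{\frac1{k+2}+\ve}.\qedhere
\]
\end{proof}

\section{Higher moments}\label{sec:moments}

Put $\chi_k=X_0(z^k)$, as constructed in Section \ref{sec:flows}. So far we have used only that zigzags have bounded length. To control the tails we use the exact length in Lemma \ref{lem:zigzag}. A polynomial of degree $k$ with $k$ real zeros already makes the longest zigzag allowed, so it leaves no room for an isolated large value.

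\begin{proposition}\label{prop:moments}
For $k\ge1$ and $p<\infty$ we have $\chi_k\in L^p$, and there is $c>0$ such that
\[
\|X_\theta(\rho^k_\theta(me_\alpha))\|_p\le\frac{C|m|^{\frac1{k+1}-c}}{|\alpha-\theta|}.
\]
\end{proposition}

\begin{proof}
For $k=1$, the variable $\chi_1$ is Gaussian. The estimate follows by interpolating between \eqref{eq:rate} and the bound $C|m|^{1/2}/|\alpha-\theta|$ in $L^{2p}$.

Let $k\ge2$, and assume the result for smaller $k$. Then \eqref{eq:poly} holds in every $L^p$ for $P\in\cP_{k-1}$. Let $\alpha$ be large and positive, let $v=v_1(\alpha)$ be as in \eqref{eq:v}, and put $Y_\theta=X_\theta(v)$. We will show that
\begin{equation}\label{eq:goal}
\|Y_0\|_p\le C\alpha^{2\ve}\qquad\text{for all $p$ and all small $\ve>0$}.
\end{equation}
This is enough. Indeed, interpolation with Lemma \ref{lem:cauchy} then gives $\|X_0(v_1(\alpha))-X_0(v_1(2\alpha))\|_p\le C\alpha^{-c}$. Summing over dyadic scales gives $\|Y_0-\chi_k\|_p\le C\alpha^{-c}$, and we conclude as in Step 4 above.

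Call a quantity \emph{negligible} if it is $O(\alpha^{-A})$ for every $A$. Bounding the lattice part and the polynomial part of $v$ separately gives
\begin{equation}\label{eq:crude}
\|Y_\theta\|_p\le C\alpha^{(k-1)/2}\qquad\text{for }|\theta|\le1.
\end{equation}
We also use the following consequence of \eqref{eq:split} and \eqref{eq:cov}. If $g\in v+\cP_{k-1}$ and $|\theta|\le\alpha/2$, then
\begin{equation}\label{eq:compare}
X_\theta(g)=Y'+Y'',\qquad Y'\overset d=\frac\alpha{\alpha-\theta}Y_0,\qquad\|Y''\|_p\le C\sum_{j=1}^{k-1}|f_g^{(j)}(\theta)|^{\frac1{j+1}}.
\end{equation}
Put $\Delta=\alpha^{-\ve/2}$, let $\theta_j=j\Delta$ range over $[0,1]$, and put $Z=\max_j|Y_{\theta_j}|$.

\emph{Step 1: a maximal inequality.} We claim that, up to a negligible error,
\begin{equation}\label{eq:maximal}
\Pp(Z>Ct)\le C\,\Pp(|Y_0|>ct)\qquad\text{uniformly for }\alpha^{\ve/2}\le t\le\alpha^{k/2}.
\end{equation}
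Fix a monic polynomial $\Pi$ of degree $k$ with $k$ distinct real zeros and $\Pi(0)<0$. Choose points $z_1<\dots<z_{k+2}$ as follows. Take one in each component of $\{\Pi\ne0\}$, except that in the component containing $0$ we take one on each side of $0$. Put $\delta=t^{1/k}\le\alpha^{1/2}$ and
\[
g=v+\bigl(t\,\Pi(z/\delta)-z^k\bigr)\in v+\cP_{k-1}.
\]
On $|z|\le C\delta$, with a suitable additive constant, $f_g(z)=t\,\Pi(z/\delta)+o(t)$, and the first $k-1$ derivatives of $f_g$ are $O(t)$. By \eqref{eq:compare} and the $L^p$ form of \eqref{eq:poly},
\[
|X_{\delta z_i}(g)|\le\tfrac12t\,|\Pi(z_i)|\ \text{ for all }i\qquad\text{and}\qquad|X_{\theta_j}(g)-Y_{\theta_j}|\le t\ \text{ for all }j,
\]
outside an event whose probability is at most $C\,\Pp(|Y_0|>ct)$ plus a negligible term. Here we used that the polynomial contributions are $O(\sqrt t)$ in every $L^p$.

Suppose that these inequalities hold and that $Y_{\theta_j}>Ct$ for some $j$, with $C$ large. Then the values of $W_\theta(g)$ at the $k+3$ points $\delta z_i$ and $\theta_j$, in increasing order, alternate in sign and exceed $ct$ in absolute value. Since $g\in G_{k-1}$ has one slope, Lemma \ref{lem:approx} allows us to apply Lemma \ref{lem:zigzag} with $d=k-1$. A $ct$-zigzag at the first $k+2$ of these points therefore has negligible probability, even after a union bound over $j$. Negative values of $Y_{\theta_j}$ are treated by taking $\Pi(0)>0$. This proves \eqref{eq:maximal}.

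\emph{Step 2: iteration.} Fix $A$ and put $\Psi(r)=\E(|Y_0|-r)_+$. By Lemma \ref{lem:approx}, we can approximate $v$ on $[-1,1]$, to within any given power of $1/\alpha$, by an element of $G_1$ with at most $k-1$ slopes and size polynomial in $\alpha$. So Corollary \ref{cor:variation} and Lemma \ref{lem:average} apply to $v$, with $J=O(\log\alpha)$ and an additional error $O(\alpha^{-A})$. For $\alpha^\ve\le r\le\alpha^{2\ve}$ and $\eta=r/(2J)$, their error terms are negligible. Averaging Lemma \ref{lem:average} over the pairs $(\theta_j,\theta_{j+1})$ and applying the corollary with $\psi(u)=u$, we obtain
\[
\min_j\E(|Y_{\theta_j}|-r)_+\le CJ\Delta\,\E(2Z-\eta)_++O(\alpha^{-A}).
\]
By \eqref{eq:compare}, the left side is at least $\Psi(2r)$ minus a negligible term. Integrating \eqref{eq:maximal}, and using \eqref{eq:crude} for $t>\alpha^{k/2}$, we find that $\E(2Z-\eta)_+$ is at most $C\Psi(c\eta)$ plus a negligible term. Therefore
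\[
\Psi(2r)\le\alpha^{-\ve/3}\,\Psi(cr/J)+O(\alpha^{-A})\qquad\text{for }\alpha^\ve\le r\le\alpha^{2\ve}.
\]
Iterate this $\lceil3A/\ve\rceil$ times, starting from $2r=\alpha^{2\ve}$. Each step reduces the argument by a logarithmic factor, so it stays in the allowed range. Since $\Psi\le\E|Y_0|\le C$ by Lemma \ref{lem:cauchy}, we get $\Psi(\alpha^{2\ve})=O(\alpha^{-A})$. Thus $\Pp(|Y_0|>2\alpha^{2\ve})$ is negligible. Together with \eqref{eq:crude} and the Cauchy--Schwarz inequality, this proves \eqref{eq:goal}.
\end{proof}

\section{The directed landscape and proof of Theorems \ref{thm:main} and \ref{thm:strong}}\label{sec:DL}

\subsection{The landscape in the lattice}
For lines $(B_j)_{j\in\Z}$, let $B[(x,i)\to(y,j)]$ be the maximal sum of increments along a nonincreasing path from line $i$ at time $x$ to line $j$ at time $y$. For $\alpha<0$, put
\[
\cL^\alpha(x,s;y,t)=B\bigl[(x-\tfrac12\alpha s,\lfloor s\alpha^3\rfloor+1)\to(y-\tfrac12\alpha t,\lfloor t\alpha^3\rfloor+1)\bigr]-\alpha^2(t-s).
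\]
We use the following results. The drift $a$ in \cite{DV} is our $2\alpha$.

\begin{theorem}[{\cite[Theorem 1.5]{DOV} and \cite[Theorems 1.5, 1.6, 1.8 and 1.9]{DV}}]\label{thm:DV}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the $B_j$ are independent Brownian lines of slope $\alpha$, then $\cL^\alpha$ converges in law to the directed landscape as $\alpha\to-\infty$, uniformly on compact sets.
\item For $n\in\Lambda$ with $n\ge0$, let $\fB^n(x)$ be the Busemann function of $\cL$ for disjoint paths ending at $(x,0)$, of which $n_\alpha$ come from the direction $\alpha$, normalized by $\fB^n(0)=0$. These are measurable functions of $\cL$, and $\fB^{e_\theta}=\fB_\theta(\cdot,0)$. The lines $\fB^{n+e_\alpha}-\fB^n$ along a sorted path from $0$ are independent Brownian lines, and the others in its box are obtained from them by Pitman transforms. That is, they have the law of $(b_\alpha(n))_{n\ge0,\,\alpha\in\R}$.
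\item If $\cL^\alpha$ is built from $B_j=\fB^{je_\alpha}-\fB^{(j-1)e_\alpha}$, $j\ge1$, then $\cL^\alpha\to\cL$ in probability on $\{s<t\le0\}$.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:identify}
The Pitman lattice carries a directed landscape $\cL$ which generates its $\sigma$-algebra up to null sets. The map $T^{2xz+tz^2}$ translates $\cL$ by $(x,t)$, the two definitions of $R_\phi$ agree, and $b_\theta(0;x)=\fB_\theta(x,0)$.
\end{proposition}

\begin{proof}
Build $\cL^\alpha$ from $B_j=b_\alpha((j-1)e_\alpha)$, $j\in\Z$, and let $\alpha\to-\infty$ along the sequence $\alpha^3=-i!$. By Theorem \ref{thm:DV}(ii) and (iii), $\cL^\alpha$ converges in probability on $\{s<t\le0\}$, and the lines $b_\beta(n)$ with $n\ge0$ are the Busemann lines of the limit.

Let $\tau$ be rational. Eventually $\tau\alpha^3$ is an integer, and then the element $v_\tau(\alpha)$ of \eqref{eq:v}, with $k=2$, is $(\tau\alpha^3e_\alpha,-\tau\alpha/2)$. Hence
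\[
\cL^\alpha(x,s;y,t)\circ T^{v_\tau(\alpha)}=\cL^\alpha(x,s+\tau;y,t+\tau).
\]
The maps $T^{v_\tau(\alpha)}$ preserve the measure and converge to $T^{\tau z^2}$. So $\cL^\alpha$ converges in probability on the whole domain. By Theorem \ref{thm:DV}(i), the limit $\cL$ is a directed landscape, and $T^{\tau z^2}$ translates it in time. This extends to real $\tau$ because, by \eqref{eq:poly} and \eqref{eq:generator}, $P\mapsto T^P$ is continuous in probability on each $\cP_k$. Spatial translations act correctly on each $\cL^\alpha$, and hence on $\cL$.

Let $\mathcal J$ replace $b_\beta(n;x)$ with $-b_\beta(-n-e_\beta;-x)$. Since $\sigma$ is an involution, $\mathcal J$ preserves \eqref{eq:square}, and hence the law of the lattice. At rational times,
\[
\cL^\alpha(x,s;y,t)\circ\mathcal J=\cL^\alpha(-y,-t;-x,-s)\circ T^{-e_\alpha}
\]
for all large $|\alpha|$ in our sequence. The maps $T^{-e_\alpha}$ tend to the identity by \eqref{eq:generator}, because $|e_\alpha|_\theta\to0$. So $\cL\circ\mathcal J$ is the rotation of $\cL$ by a half turn. It follows that the lines on the edges in $\{n\le0\}$ are functions of $\cL$ as well. Every box containing $0$ is crossed by an increasing path through $0$, and this path determines the box. Hence $\cL$ generates the $\sigma$-algebra.

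Finally, the scalings and shears of $\cL$ commute with the half turn, and they transform its Busemann lines by the formula that defines $R_\phi$ on the lattice. So the two definitions agree on the lines in $\{n\ge0\}$ and $\{n\le0\}$, and therefore everywhere.
\end{proof}

\subsection{Mixing}
The following argument is of Mautner type: the shear transfers ergodicity of the first flow to all the others.

\begin{lemma}\label{lem:mixing}
For every nonconstant $P$, the flow $(T^{sP})_{s\in\R}$ is mixing.
\end{lemma}

\begin{proof}
The lines in a box are a function of finitely many independent Brownian motions, and this function commutes with spatial shifts. So the first flow is mixing.

Let $P$ have degree $k\ge2$. The group $\cP_k\cong\R^k$ acts strongly continuously on the space of mean zero functions in $L^2$, which is separable by Proposition \ref{prop:identify}. Let $\mu$ be a measure of maximal spectral type on the dual space $\cP_k^*$. Since the first flow is ergodic, $\omega(z)\ne0$ for $\mu$-almost every $\omega$. For such $\omega$, the function $c\mapsto\omega(P(z+c))$ is a polynomial of degree exactly $k-1\ge1$.

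Let $E\subset\R$ be a Borel set of Lebesgue measure zero. By Fubini's theorem, $\mu\{\omega:\omega(P(z+c))\in E\}=0$ for almost every $c$. By \eqref{eq:cov}, the flows of $P(z+c)$ and $P$ are conjugate, so $\mu\{\omega:\omega(P)\in E\}=0$. Thus the flow of $P$ has absolutely continuous spectrum, and it is mixing by the Riemann--Lebesgue lemma.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The landscape takes values in a Polish space and generates the $\sigma$-algebra. So each $T^P$ is induced by a measurable map $\Phi^P$ of the landscape, and each $X_\theta(P)$ is a function of it. Items \ref{m:group} and \ref{m:cov} follow from Propositions \ref{prop:flows} and \ref{prop:identify}. Item \ref{m:mix} is Lemma \ref{lem:mixing}, together with the continuity noted in the proof of Proposition \ref{prop:identify}.

For \ref{m:low}, it remains to identify $X_\theta(tz^2)$. The variables $X_0(2xz+tz^2)$ and $\fB_0(x,t)$ both satisfy \eqref{eq:cocycle}, and they agree when $t=0$. By \eqref{eq:comm}, the difference $D(t)=X_0(tz^2)-\fB_0(0,t)$ is invariant under spatial shifts, so it is deterministic. Additivity gives $D(2t)=2D(t)$, while scaling gives $D(2t)=2^{1/3}D(t)$. Hence $D=0$. The case of general $\theta$ follows by a shear.

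For the upper bound in \ref{m:mom}, expand $P$ in powers of $z-\theta$ and use Proposition \ref{prop:moments}. For the lower bound, we may take $\theta=0$ and $p=1$. Both sides are continuous on $\cP_k$ and scale in the same way under $z\mapsto\lambda z$. By compactness, it suffices to show that $|P|_0>0$ for nonconstant $P$. If $X_0(P)=0$, then \eqref{eq:comm} with $g=P$ and $h=e_1$ gives $Q_{01}\circ T^P=Q_{01}$. Since $Q_{01}$ is exponentially distributed, this contradicts Lemma \ref{lem:mixing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Use the coupling of Proposition \ref{prop:identify}. By \eqref{eq:cocycle}, $X_\theta(n)-X_\theta(\pi_\theta^kf_n)$ is a sum over $\alpha$ of shifts of the variables $X_\theta(\rho_\theta^k(n_\alpha e_\alpha))$. Apply \eqref{eq:rate} and Proposition \ref{prop:moments}.
\end{proof}

\begin{thebibliography}{DKK12}

\bibitem[BBO05]{BBO} P.~Biane, P.~Bougerol and N.~O'Connell. Littelmann paths and Brownian paths. \emph{Duke Math. J.}, 130:127--167, 2005.

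\bibitem[BBW23]{BBW} D.~Betea, J.~Bouttier and H.~Walsh. Multicritical Schur measures and higher-order analogues of the Tracy--Widom distribution. arXiv:2307.05303.

\bibitem[BCS06]{BCS} M.~Bal\'azs, E.~Cator and T.~Sepp\"al\"ainen. Cube root fluctuations for the corner growth model associated to the exclusion process. \emph{Electron. J. Probab.}, 11:1094--1132, 2006.

\bibitem[Bha24]{Bha1} M.~Bhatia. Duality in the directed landscape and its applications to fractal geometry. \emph{Int. Math. Res. Not.}, 2024.

\bibitem[Bha26]{Bha2} M.~Bhatia. A non-trivial dynamics on the directed landscape. arXiv:2609.35124.

\bibitem[BR00]{BR} J.~Baik and E.~M. Rains. Limiting distributions for a polynuclear growth model with external sources. \emph{J. Stat. Phys.}, 100:523--541, 2000.

\bibitem[BSS24]{BSS} O.~Busani, T.~Sepp\"al\"ainen and E.~Sorensen. The stationary horizon and semi-infinite geodesics in the directed landscape. \emph{Ann. Probab.}, 52:1--66, 2024.

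\bibitem[CGS24]{CGS} I.~Corwin, Y.~Gu and E.~Sorensen. Periodic Pitman transforms and jointly invariant measures. arXiv:2409.03613.

\bibitem[CS21]{CS} D.~A. Croydon and M.~Sasada. Discrete integrable systems and Pitman's transformation. \emph{Adv. Stud. Pure Math.}, 87:381--402, 2021.

\bibitem[DKK12]{DKK} V.~I. Danilov, A.~V. Karzanov and G.~A. Koshevoy. Planar flows and quadratic relations over semirings. \emph{J. Algebraic Combin.}, 36:441--474, 2012.

\bibitem[DOV22]{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag. The directed landscape. \emph{Acta Math.}, 229:201--285, 2022.

\bibitem[DV24]{DV} D.~Dauvergne and B.~Vir\'ag. The directed landscape from Brownian motion. arXiv:2405.00194, revised version.

\bibitem[E+25]{Eng} E.~R. Engel, B.~J. Kra-Caskey, O.~Lazorenko, C.~H. Maia de Oliveira, E.~Sorensen, I.~Wong, R.~Xu and X.~Zhang. The discrete periodic Pitman transform: invariances, braid relations, and Burke properties. arXiv:2508.05603.

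\bibitem[Hir81]{Hir} R.~Hirota. Discrete analogue of a generalized Toda equation. \emph{J. Phys. Soc. Japan}, 50:3785--3791, 1981.

\bibitem[HW90]{HW} J.~M. Harrison and R.~J. Williams. On the quasireversibility of a multiclass Brownian service station. \emph{Ann. Probab.}, 18:1249--1268, 1990.

\bibitem[LMS18]{LMS} P.~Le Doussal, S.~N. Majumdar and G.~Schehr. Multicritical edge statistics for the momenta of fermions in nonharmonic traps. \emph{Phys. Rev. Lett.}, 121:030603, 2018.

\bibitem[Miw82]{Miw} T.~Miwa. On Hirota's difference equations. \emph{Proc. Japan Acad. Ser. A}, 58:9--12, 1982.

\bibitem[O'C12]{OC} N.~O'Connell. Directed polymers and the quantum Toda lattice. \emph{Ann. Probab.}, 40:437--458, 2012.

\bibitem[OY01]{OY} N.~O'Connell and M.~Yor. Brownian analogues of Burke's theorem. \emph{Stochastic Process. Appl.}, 96:285--304, 2001.

\bibitem[QR22]{QR} J.~Quastel and D.~Remenik. KP governs random growth off a 1-dimensional substrate. \emph{Forum Math. Pi}, 10:e10, 2022.

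\bibitem[RV21]{RV} M.~Rahman and B.~Vir\'ag. Infinite geodesics, competition interfaces and the second class particle in the scaling limit. arXiv:2112.06849.

\end{thebibliography}
\end{document}
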